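\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Fractional capillarity in three dimensions]{Minimizing cones and boundary regularity for fractional capillarity in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{49Q05, 35R11, 35B65, 76B45}
\keywords{Nonlocal capillarity, Young's law, minimizing cones, boundary regularity, regional fractional Laplacian}

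\begin{abstract}
For every order $s\in(0,1)$ and every adhesion coefficient $\sigma\in(-1,1)$, we show that the non-trivial minimizing cones of the fractional capillarity energy in $\R^3_+$ are wedges. We deduce that three-dimensional droplets have no singular points on the wall of a $C^{1,1}$ container.
\end{abstract}
\maketitle

\section{Introduction}
In Gauss' model of a liquid droplet, surface tension is proportional to area. Maggi and Valdinoci \cite{MV} replaced area by a long-range interaction. For $n\ge2$ and $s\in(0,1)$ let
\[
K(x)=|x|^{-n-s},\qquad I(A,B)=\int_A\int_BK(x-x')\dd x'\dd x .
\]
Given a container $\Omega\subset\R^n$ and $\sigma\in(-1,1)$, the energy of a droplet $E\subset\Omega$ is
\begin{equation}\label{eq:energy}
\mathcal C(E)=I(E,\Omega\setminus E)+\sigma I(E,\Omega^c).
\end{equation}
They proved that minimizers of prescribed volume exist. They also proved that \emph{if} the interface $M=\overline{\Omega\cap\partial E}$ is regular up to the wall $\partial\Omega$, then it meets the wall at a fixed angle $\theta\in(0,\pi)$. This fractional Young's law can be written as
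\begin{equation}\label{eq:young}
\int_0^\theta\sin^s\varphi\dd\varphi=\frac{1+\sigma}2\int_0^\pi\sin^s\varphi\dd\varphi .
\end{equation}

For Gauss' model in $\R^3$, regularity at the wall is a theorem of Taylor \cite{Tay}. For \eqref{eq:energy} it is posed as an open problem by Dipierro, Maggi and Valdinoci \cite{DMV}. They classify the minimizing cones in the half-plane, and they ask for a classification in higher dimensions and for a boundary regularity criterion. We classify the cones in $\R^3_+$ and obtain the fractional version of Taylor's theorem for all $s$ and $\sigma$.

\subsection{Main results}
A \emph{Young wedge} is a set $\{x\in\R^n_+: x\cdot\xi<0\}$ with $|\xi|=1$ and $\xi_n=\cos\theta$. The other notions below are defined in Section \ref{sec:min}.

\begin{Theorem}\label{thm:cones}
Let $s\in(0,1)$ and $\sigma\in(-1,1)$. Every minimizing cone in $\R^3_+$, other than $\emptyset$ and $\R^3_+$, is a Young wedge.
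\end{Theorem}

For droplets in a curved container this has the following consequence.

\begin{Theorem}\label{thm:reg}
Let $s\in(0,1)$, $\sigma\in(-1,1)$, and let $E$ be an almost minimizer of \eqref{eq:energy} in a bounded $C^{1,1}$ domain $\Omega\subset\R^n$. There is a closed set $\Sigma\subset M\cap\partial\Omega$ with
\[
\Sigma=\emptyset\quad\text{if }n\le3,\qquad\dim_{\mathcal H}\Sigma\le n-4\quad\text{if }n\ge4,
\]
such that the following holds for every $\alpha\in(0,s)$. Near each point of $(M\cap\partial\Omega)\setminus\Sigma$, the interface $M$ is a $C^{1,\alpha}$ hypersurface with boundary which meets $\partial\Omega$ at the angle $\theta$.
\end{Theorem}

\begin{Remark}\leavevmode
\begin{itemize}
\item Minimizers of prescribed volume, with or without a $C^1$ potential such as gravity, are almost minimizers \cite[Sec.~1.5]{MV}. Hence in $\R^3$ they satisfy Young's law at every contact point.
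\item The case $\sigma=0$ is the fractional relative isoperimetric problem.
\item We do not perturb from $s=1$. Theorem \ref{thm:cones} rests on one pointwise inequality on the sphere, Proposition \ref{prop:barrier}, in which $\sigma$ does not appear.
\item Our results concern the wall. We do not study singular points inside $\Omega$.
\end{itemize}
\end{Remark}

Two questions are left open.
\begin{enumerate}
\item[i)] We do not know the smallest dimension in which $\Sigma$ can be non-empty.
\item[ii)] We do not know whether the contact line is $C^\infty$ when the data are smooth.
\end{enumerate}

\subsection{Related literature}
For the classical energy, De Philippis and Maggi \cite{DPM} proved partial regularity at the wall for anisotropic surface tensions. Chodosh, Edelen and Li \cite{CEL} improved the bound on the singular set in the isotropic case.

The interior theory of the fractional perimeter is due to Caffarelli, Roquejoffre and Savin \cite{CRS}; see \cite{DSVV} for a recent treatment of almost minimizers. Savin and Valdinoci \cite{SV} classified planar minimizing cones by comparing a cone with its translates, a method developed further in \cite{CSV}. Stability inequalities with Hardy-type cut-offs were applied to nonlocal cones in \cite{DPW} and in \cite{CCS}, where stable cones in $\R^3$ are shown to be flat for $s$ near $1$.

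The closest works to ours are \cite{MV} and \cite{DMV}. At the wall they provide density estimates, a monotonicity formula and the classification of planar cones; see Theorem \ref{thm:known}. The argument of \cite{DMV} follows \cite{SV}. Translating a cone inside $B_R$ costs an energy of order $R^{n-2-s}$, so that argument is limited to $n=2$. We know of no published classification for $n=3$, for any $s$ or $\sigma$.

Our starting point is the work of Svinger \cite{Svi} on linear operators with vanishing horizon. Extending a computation from \cite{BBC}, he observes that symmetry, scaling and tangential invariance of a kernel determine the sign of its action on powers: one pairs the scales $t$ and $1/t$. He transfers the computation to $C^{1,1}$ domains with touching balls, which gives barriers, and concludes by a blow-up and a Liouville theorem. Liouville theorems for nonlocal Neumann problems appear in \cite{Fall,FR,AFR,DRVW}. The one we need is of this known type, and we include a short proof.

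\subsection{Strategy of the proof}
We apply the pairing of scales from \cite{Svi} in the radial variable of a cone. For the self-dual power $|x|^{-(1-s)/2}$, it turns the second variation into a competition between two kernels $k$ and $m$ on the curve $\gamma=M\cap S^2$. Only variations parallel to the wall are allowed. They see the horizontal part $gN$ of the normal, where $g>0$ and $|N|=1$. The kernel $k$ multiplies $|N(x)-N(y)|^2$ and lowers the energy, while $m$ is the cost of the radial cut-off.

The difficulty is that $m$ is singular and that we have no explicit control on how the weight $g$ concentrates. We use instead that $gN$ is a horizontal gradient. Every function $\Gamma$ of degree $-1$ therefore gives an integral identity on $\gamma$. We construct a barrier $\Gamma$ which absorbs the singularity of $m$. After centring the variation at the mean of $N$, in the spirit of Hersch's balancing argument, we find that $N$ is constant.

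This argument needs $\gamma$ to be $C^1$ up to its end points. We obtain this from a flatness criterion, which we prove by the scheme of \cite{Svi} combined with the iteration of \cite{CRS} and the calibrations of Cabr\'e \cite{Cab} and Pagliari \cite{Pag}. The blow-up limit solves the Neumann problem for the regional fractional Laplacian of order $1+s$.

\subsection{Outline}
Section \ref{sec:prelim} collects definitions and explicit computations. Section \ref{sec:barrier} constructs the barrier, and Section \ref{sec:cones} classifies the cones that are regular away from the vertex. Sections \ref{sec:liouville} and \ref{sec:flat} contain the Liouville theorem and the flatness criterion. The main theorems are proved in Section \ref{sec:main}. Some elementary inequalities are deferred to the appendix.

\section{Preliminaries}\label{sec:prelim}
We write $\bar s=(1+s)/2$ and $d_\Omega=\dist(\cdot,\Omega^c)$. Constants $c,C>0$ may vary between occurrences. Relations between measurable sets hold up to null sets. The set $\spt A$ consists of all $x$ with $|A\cap B_r(x)|>0$ for every $r>0$. The precise definition of the interface is $M=\spt E\cap\spt(\Omega\setminus E)$.

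We say that $\Omega$ satisfies the \emph{$R$-ball condition} if every $p\in\partial\Omega$ is touched by balls of radius $R$ from both sides. The inner unit normal $\nu$ then satisfies $|\nu(p)-\nu(p')|\le|p-p'|/R$.

\subsection{Minimality concept}\label{sec:min}
For a ball $U$, let $\mathcal C(E;U)$ be the energy \eqref{eq:energy} with all pairs of points in $U^c\times U^c$ left out.

\begin{Definition}
A set $E\subset\Omega$ is a \emph{$\Lambda$-minimizer in $U$} if $\mathcal C(E;U)<\infty$ and
\[
\mathcal C(E;U)\le\mathcal C(F;U)+\Lambda|E\Delta F|\qquad\text{for all }F\subset\Omega\text{ with }E\Delta F\subset U.
\]
It is an \emph{almost minimizer} if this holds, for some $\Lambda\ge0$, in all sufficiently small balls. It is \emph{minimizing} if this holds with $\Lambda=0$ in all balls.

A point $x\in M\cap\partial\Omega$ is \emph{regular} if $E=\Omega\cap\{\Psi<0\}$ near $x$, where $\Psi\in C^1$, $\nabla\Psi\ne0$, and $\nabla\Psi\cdot\nu=|\nabla\Psi|\cos\theta$ on $\{\Psi=0\}\cap\partial\Omega$. The other points of $M\cap\partial\Omega$ form the closed set $\Sigma=\Sigma(E)$.
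\end{Definition}

These notions are invariant under the \emph{exchange of phases} $(E,\sigma,\theta)\mapsto(\Omega\setminus E,-\sigma,\pi-\theta)$. We use the following known results.

\begin{Theorem}\label{thm:known}
Let $E$ be an almost minimizer in a bounded $C^{1,1}$ domain or a minimizing set in a half-space.
\begin{enumerate}
\item[(a)] \cite[Thm.~1.7]{MV} For $x\in M$ and small $r$, both $E$ and $\Omega\setminus E$ have measure at least $cr^n$ in $B_r(x)$.
\item[(b)] \cite[Thm.~1.6]{MV} The set $M\cap\Omega$ is a $C^1$ hypersurface outside a relatively closed set of dimension at most $n-3$.
\item[(c)] \cite[Thm.~A.2]{MV}, \cite[Thm.~1.2, Cor.~1.3]{DMV} If $x\in M\cap\partial\Omega$ and $r_j\to0$, then a subsequence of $(E-x)/r_j$ converges in $L^1_{loc}$ to a minimizing set in a half-space. If $E$ itself is minimizing in a half-space, then the limit is a cone.
\item[(d)] \cite[Thm.~1.4]{DMV} The non-trivial minimizing cones in $\R^2_+$ are Young wedges.
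\end{enumerate}
\end{Theorem}

We also note that
\begin{equation}\label{eq:cyl}
\R\times E'\text{ is minimizing in }\R^n_+\quad\Longrightarrow\quad E'\text{ is minimizing in }\R^{n-1}_+ .
\end{equation}
Indeed, replace $E'$ by a competitor $F'$ for $|x_1|<T$. The energy changes by $cT$ times the energy difference of $F'$ and $E'$, plus $O(T^{1-s})$. Now let $T\to\infty$.

\subsection{Calculations in the half-space}
Write $x=(y,z)\in\R^{n-1}\times\R$. Let $\phi\in C^2(\R^{n-1})$ have bounded first and second derivatives, and set $\Phi(x)=z-\phi(y)$. We define
\begin{align*}
h_\phi(x)&=\mathrm{p.v.}\int_\Omega\sgn\big(\Phi(x')-\Phi(x)\big)K(x-x')\dd x'+\sigma\int_{\Omega^c}K(x-x')\dd x',\\
J_\phi(A,B)&=\int_A\int_B\chi_{\{\Phi(x)>\Phi(x')\}}K(x-x')\dd x'\dd x .
\end{align*}

\begin{Lemma}\label{lem:curv}
Let $\Omega$ satisfy the $R$-ball condition, and let $p$ be a boundary point nearest to $x\in\Omega$. Then
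\[
\Big|h_\phi(x)-\omega\Big(\frac{\nabla\Phi(x)\cdot\nu(p)}{|\nabla\Phi(x)|}\Big)d_\Omega(x)^{-s}\Big|\le CR^{-s}+2\int_{\R^{n-1}}\frac{|\phi(y+y')-\phi(y)-\nabla\phi(y)\cdot y'|}{|y'|^{n+s}}\dd y',
\]
where $\omega(\cos\vartheta)=c_{n,s}\int_\vartheta^\theta\sin^s\varphi\dd\varphi$. In particular, $\omega(\tau)$ has the sign of $\tau-\cos\theta$, and $|\omega(\tau)|\le C|\tau-\cos\theta|$.
\end{Lemma}
\begin{proof}
First let $\Omega$ be a half-space and $\Phi$ affine, with angle $\vartheta$ between $\nabla\Phi$ and $\nu$. By oddness, the first integral in $h_\phi$ equals minus the same integral over $\Omega^c$. Polar coordinates give
\[
d_\Omega^s\,h_\phi=\frac1s\int_{S^{n-1}}\big(\sigma+\sgn(\xi\cdot\nabla\Phi)\big)(\xi\cdot\nu)_+^s\dd\xi=c\int_0^\pi\big(\sigma+\sgn(\varphi-\vartheta)\big)\sin^s\varphi\dd\varphi .
\]
By \eqref{eq:young} this is $\omega(\cos\vartheta)$. Its vanishing is the definition of the contact angle in \cite{MV}.

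In general, replacing $\phi$ by its tangent function at $y$ changes the integrand only between the two graphs. This produces the last error term. Next, the two touching balls show that $\Omega$ and its tangent half-space at $p$ differ only in $\{x':|(x'-p)\cdot\nu(p)|\le|x'-p|^2/(2R)\}$. Both sets contain $B_{d_\Omega(x)}(x)$, so $|x'-p|\le2|x'-x|$ where they differ. The resulting error is at most $C\int_0^\infty\min\{1,r/R\}r^{-1-s}\dd r=CR^{-s}$.
\end{proof}

\begin{Lemma}\label{lem:comp}
Let $\Omega$ satisfy a ball condition, let $E$ be a $\Lambda$-minimizer in $U$, and let $A\subset E\cap U$. Then
\[
2J_\phi(A,\Omega\setminus E)\le2J_\phi(E\setminus A,A)+\int_A(\Lambda-h_\phi).
\]
\end{Lemma}
\begin{proof}
The truncated integrals defining $h_\phi$ are bounded by $C(1+d_\Omega^{-s})$, and their integrand is antisymmetric. Hence
\[
\int_Ah_\phi=\lim_{\delta\to0}\int_A\int_{(\Omega\setminus A)\setminus B_\delta(x)}\sgn\big(\Phi(x')-\Phi(x)\big)K(x-x')\dd x'\dd x+\sigma I(A,\Omega^c).
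\]
If $I(A,E\setminus A)=\infty$, then finiteness of this limit forces $J_\phi(E\setminus A,A)=\infty$. Otherwise, comparing $E$ with $E\setminus A$ gives $I(A,\Omega\setminus E)-I(A,E\setminus A)+\sigma I(A,\Omega^c)\le\Lambda|A|$, and we subtract the identity from this inequality.
\end{proof}

\subsection{Calculations on cones}
Let $n=3$ and $\beta=(1-s)/2$. For $x,y\in S^2$ we set $w=|x-y|/2$ and
\[
k=\int_\R\frac{\cosh\beta\tau}{(4\sinh^2\frac\tau2+4w^2)^{\frac{3+s}2}}\dd\tau,\qquad m=\int_\R\frac{\cosh\beta\tau-1}{(4\sinh^2\frac\tau2+4w^2)^{\frac{3+s}2}}\dd\tau .
\]
If $x\cdot y>0$, then $t$ denotes the tangent of the angle between $x$ and $y$. Thus $x\cdot y=1-2w^2=(1+t^2)^{-1/2}$. We further set
\begin{gather*}
\lambda=\frac1{(1+s)(2+s)},\qquad C_s=\int_\R(1+u^2)^{-\frac{3+s}2}\dd u,\qquad A_s=\frac{(1-s)^2}8C_s,\\
\bar m(w)=\frac{\log(1/w)}{2(1-w^2)}-\frac{\pi-3}4,\qquad\Xi(s)=(1-s)^2(1+s)(1+\tfrac s2)e^{s/2},
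\end{gather*}
with $\bar m(1)=1-\pi/4$. H\"older's inequality gives $C_s\le C_0^{1-s}C_1^s=2(\pi/4)^s$.

\begin{Lemma}\label{lem:kernels}\leavevmode
\begin{enumerate}
\item[(i)] We have $k\ge\lambda w^{-2-s}$. If $x\cdot y>0$, then also $k\ge C_st^{-2-s}$.
\item[(ii)] The kernel $m$ is a decreasing convex function of $w^2$, and $-\mathrm dm/\mathrm dt\le A_st^{-1-s}$.
\item[(iii)] If $w\,\bar m(w)\ge0.12$, then $m\le\lambda\,\Xi(s)\,\bar m(w)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(i) Substitute $\sinh\frac\tau2=wu$. Since $\cosh(\beta\tau)/\cosh(\tau/2)$ decreases in $|\tau|$, we see that $w^{2+s}k$ decreases in $w$. The substitution $r=e^\tau$ gives $k=\int_0^\infty r|x-ry|^{-3-s}\dd r$, which equals $\lambda$ for $w=1$. Extending this integral to $r\in\R$ decreases it and yields $C_s(x\cdot y)^{-1-s}t^{-2-s}$.

(ii) The first claim is clear. Put $d=2w$ and $u=2\sinh\frac\tau2$. Then $\cosh\beta\tau-1\le\beta^2u^2/2$ and $\mathrm d\tau\le\mathrm du$. Hence, integrating by parts,
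\[
-\frac{\mathrm dm}{\mathrm dd}\le\frac{\beta^2}2(3+s)\,d\int_\R u^2(u^2+d^2)^{-\frac{5+s}2}\dd u=A_sd^{-1-s}.
\]
It remains to use $d\ge(x\cdot y)t$ and $\mathrm dd/\mathrm dt\le(x\cdot y)^2$.

(iii) We have $\cosh\beta\tau-1\le(1-s)^2(\cosh\frac\tau2-1)$. Let $j_s$ be the integral defining $m$, with numerator $\cosh\frac\tau2-1$. Then $m\le(1-s)^2j_0^{1-s}j_1^s$. As in (ii), $2j_1\le\frac14\int_\R u^2(u^2+d^2)^{-2}\dd u=\pi/(16w)$. Expanding in powers of $1-w^2$ gives, with Euler's Gamma function,
\[
2j_0=\sum_{i\ge0}\Big(1-\frac{\Gamma(i+\frac32)^2}{i!\,(i+1)!}\Big)(1-w^2)^i\le1-\frac\pi4+\sum_{i\ge1}\frac{(1-w^2)^i}{4(i+1)}=\bar m(w).
\]
Here we used Watson's inequality $\Gamma(i+\frac32)^2\ge(i+\frac34)(i!)^2$ from \cite{Wat}. The claim follows because $\pi/16\le0.12\sqrt e$.
\end{proof}

\section{A barrier on the sphere}\label{sec:barrier}
In this section $x\in S^2$ is fixed, and $k$ and $m$ are functions of $y\in S^2$.

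\begin{Proposition}\label{prop:barrier}
Let $p\in S^2$ with $0\le x\cdot p<1$. There is a continuous function $\Gamma$ on $\R^3\setminus\{0\}$, homogeneous of degree $-1$, with the following properties. On $S^2\setminus\{x\}$ it is piecewise $C^1$, the pieces being separated by at most two circles centred at $x$, and $|\nabla\Gamma(y)|\le C|x-y|^{-s}$. For every $b\in[0,1]$, with $\lambda_b=\frac74(1+b^2)\lambda$,
\begin{equation}\label{eq:barrier}
m+\frac{\big(\lambda_b+(1+b)|\nabla\Gamma|\big)^2}{2(1+b^2)k}<\lambda_b-\partial_p\Gamma\qquad\text{on }S^2\setminus\{x\}.
\end{equation}
On the circles, $\nabla\Gamma$ denotes the limit from the side away from $x$.
\end{Proposition}

The construction uses
\[
\rho=\frac14,\qquad P(t)=\frac{A_s}s\int_0^t(\tau^{-s}-\rho^{-s})_+\dd\tau,\qquad\mu(t)=P(t)-tP'(t)=\frac{A_s}{1-s}\min\{t,\rho\}^{1-s},
\]
and the constants $\eta$ and $L$ given by $2+\eta=4/(1+\sqrt{1-s})$ and $L=(2+\eta)\mu(\rho)$. Note that $P\le\mu(\rho)$, with equality for $t\ge\rho$. Set $\Theta(s)=(1-s)^{3/4}(1+s)(1+\frac s2)$. Since $1+\sqrt{1-s}\ge2(1-s)^{1/4}$, we have
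\begin{equation}\label{eq:L}
\eta=\frac s8(2+\eta)^2,\qquad L\le\frac1{16}(1-s)^{3/4}4^sC_s\le\frac\lambda4\Theta(s)\pi^s .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:barrier}]
\emph{Step 1: Definition of $\Gamma$.} Let $x\cdot p>0$. Write $p=(x-q)/\sqrt{1+\eps^2}$ with $q\in x^\perp$ and $\eps=|q|>0$. Let $G$ be the function on the plane $x^\perp$ given by Lemma \ref{lem:plane} below. We set $\Gamma(y)=0$ for $x\cdot y\le0$, and otherwise
\[
\Gamma(y)=\sqrt{1+\eps^2}\;\frac{x\cdot y}{|y|^2}\,G(z),\qquad z=\frac y{x\cdot y}-x .
\]
Here $|z|=t$, and we write $r=t+\eps$. On $S^2$ we have
\[
\nabla\Gamma=\sqrt{1+\eps^2}\,\big[G\,(x-2(x\cdot y)y)+\nabla G-(z\cdot\nabla G)x\big].
\]
Together with Lemma \ref{lem:plane}, this gives
\begin{align}
-\partial_p\Gamma&=G+(z+q)\cdot\nabla G-\frac{2(t^2+q\cdot z)}{1+t^2}G\ge P'(t)+\eta P'(r)-\frac{2t}{1+t^2}L,\label{eq:dp}\\
|\nabla\Gamma|^2&=(1+\eps^2)\big(|\nabla G|^2+(G-t\partial_tG)^2\big).\label{eq:grad}
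\end{align}
We have $(1+\eps^2)/r^2\le\max\{1,t^{-2}\}$ and $|G-t\partial_tG|\le2L/r$. For $t\ge1$ we even have $|G-t\partial_tG|\le L(r+t)/r^2$, where $(r+t)/r^2\le\min\{2/t,1/\eps\}$. Therefore
\begin{equation}\label{eq:f}
|\nabla\Gamma|^2\le L^2f(t),\qquad f(t)=\begin{cases}t^{-4}+4t^{-2},&t\le1,\\1+5t^{-2},&t>1.\end{cases}
\end{equation}
If $x\cdot p=0$, we let $\eps\to\infty$ with $q=-\eps p$. Then $\eps G$ converges in $C^1_{loc}(x^\perp\setminus\{0\})$ to $(1+\eta)\mu(\rho)-P(t)\,z\cdot p/t$. The estimates below are uniform in $\eps$, so they hold for this limit.

\emph{Step 2: The hemisphere $x\cdot y\le0$.} Here it suffices to show $m/\lambda+\frac{49}{32}w^2<\frac74$. The left-hand side is convex in $w^2\in[\frac12,1]$. By Lemma \ref{lem:kernels} and $\Xi\le1$, its values at the end points are at most $1.08$ and $1-\frac\pi4+\frac{49}{32}<1.746$.

\emph{Step 3: Bounds for $x\cdot y>0$.} We split $(0,\infty)$ into eleven consecutive intervals $(t_-,t_+]$. On each of them, the table gives upper bounds $W$ for $w$, $S$ for $2t/(1+t^2)$, and $m_-$ for the value of $\bar m$ at $t=\max\{t_-,\rho\}$. At these points $w\bar m(w)\ge0.12$. The rows $v$ and $B$ are explained below.
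\[
\footnotesize\setlength{\arraycolsep}{3.5pt}
\begin{array}{c|ccccccccccc}
t_+&1/3&1/2&3/4&1&4/3&7/4&5/2&7/2&5&10&\infty\\\hline
W&.161&.230&.317&.383&.448&.502&.561&.603&.634&.672&.708\\
S&.6&.8&.96&1&1&.96&.862&.690&.529&.385&.199\\
m_-&1.032&.905&.741&.605&.528&.468&.426&.387&.363&.346&.328\\
v&.64&.59&.48&.41&.41&.40&.39&.37&.35&.35&.351\\\hline
B\le&1.718&1.729&1.652&1.571&1.633&1.682&1.731&1.703&1.671&1.713&1.742
\end{array}
\]
Lemma \ref{lem:kernels} gives $m\le P'(t)+\lambda\Xi m_-$. By \eqref{eq:L} and Lemma \ref{lem:s}, $L\le\lambda(0.85-\Xi/2)$ and $0\le\Xi\le1$. So \eqref{eq:dp} yields
\begin{equation}\label{eq:lin}
m+\partial_p\Gamma+\eta P'(r)\le\lambda\big(\max\{m_-,S/2\}+0.35\,S\big).
\end{equation}
We claim that
\begin{equation}\label{eq:quad}
\frac\lambda k\le W^2,\qquad\frac{|\nabla\Gamma|}k\le vW,\qquad\frac{|\nabla\Gamma|^2}k\le\lambda v^2+\eta P'(r).
\end{equation}
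The first bound follows from Lemma \ref{lem:kernels}.

Let $t>1/3$. Then $\pi\sqrt w\in[1,\pi]$, and Lemma \ref{lem:s} gives $\Theta(s)(\pi\sqrt w)^s\le1.19(\pi\sqrt w)^{1/2}$. By \eqref{eq:L} and \eqref{eq:f},
\[
\frac{|\nabla\Gamma|^2}{\lambda k}\le\frac{L^2}{\lambda^2}w^{2+s}f(t)\le0.28\,w^{5/2}f(t).
\]
Since $\mathrm d\log w/\mathrm d\log t\le(1+t^2)^{-1/2}$, the function $w^{5/2}f$ decreases on $(0,1]$ and $w^{5/2}t^{-2}$ decreases on $[1,\infty)$. Evaluating each monotone term at the unfavourable end point gives $0.28\,w^{5/2}f\le v^2$. This implies the other two bounds in \eqref{eq:quad}.

Let $t\le1/3$. Now we use $k\ge C_st^{-2-s}$. By \eqref{eq:L} and \eqref{eq:f},
\[
|\nabla\Gamma|/k\le\tfrac1{16}(1-s)^{3/4}(4t)^s\sqrt{1+4t^2}\le0.076\le vW .
\]
Set $Z=L^2\rho^{s-2}/C_s=\frac18(2+\eta)^2A_s\rho^{-s}$. By \eqref{eq:L} and Lemma \ref{lem:s}, $Z\le1.245\,\lambda/4$, and so $\frac{21}{16}Z\le\lambda v^2$. If $\rho\le t\le1/3$, then $|\nabla\Gamma|^2/k\le Z(1+4t^2)/(4t)\le\frac54Z$. If $t\le\rho$, put $\bar r=\min\{r,\rho\}\ge t$. Then $(1+\eps^2)\mu(r)^2/r^2\le(1+\bar r^2)\mu(\bar r)^2/\bar r^2$. Hence \eqref{eq:grad}, Lemma \ref{lem:plane} and the identity in \eqref{eq:L} give
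\[
\frac{|\nabla\Gamma|^2}k\le\frac{(2+\eta)^2}8A_s(1+\bar r^2)\bar r^{-s}+4\rho^2Z\le\eta P'(r)+(1+5\rho^2)Z .
\]
As $1+5\rho^2=\frac{21}{16}$, this proves \eqref{eq:quad}.

\emph{Step 4: Conclusion.} Let $X=\frac74W+v$. We expand the square in \eqref{eq:barrier} and use \eqref{eq: quad} together with $(1+b)^2/(1+b^2)\le\min\{2,1+2b\}$. The fraction in \eqref{eq:barrier} is then at most
\[
\eta P'(r)+\lambda\big(\tfrac12X^2+bvX+\tfrac{49}{32}b^2W^2\big).
\]
We add \eqref{eq:lin}, subtract $\lambda_b$ and maximize over $b\in\R$. The left-hand side of \eqref{eq:barrier} minus its right-hand side is at most $\lambda(B-\frac74)$, where
\[
B=\max\{m_-,S/2\}+0.35\,S+\frac{X^2}2+\frac{v^2X^2}{7-\frac{49}8W^2}.
\]
By the last row of the table, $B<\frac74$.
\end{proof}

\begin{Lemma}\label{lem:plane}
Let $q\in\R^2$ with $|q|=\eps>0$. For $z\in\R^2$ write $t=|z|$, $r=t+\eps$ and $\kappa=z\cdot q/(t\eps)$. Define
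\[
G_\pm(t)=\frac{P(\eps)\pm P(t)}{\eps\pm t},\qquad G(z)=\frac{1+\kappa}2G_+(t)+\frac{1-\kappa}2G_-(t)+\eta\frac{P(r)}r .
\]
Then $G$ is continuous, $|\nabla G|=O(t^{-s})$ as $t\to0$, and
\[
G+(z+q)\cdot\nabla G\ge P'(t)+\eta P'(r),\qquad0\le G\le\frac Lr,\qquad|\nabla G|\le(2+\eta)\frac{\mu(r)}{tr}.
\]
For $t\ge1$ we also have $|\partial_tG|\le L/r^2$.
\end{Lemma}
\begin{proof}
Let $h(t)=P(t)/t$, so that $h'=-\mu/t^2$. Then $h$ is decreasing, and it is a convex function of $t^2$. Hence
\[
\psi(t):=\frac{G_+-G_-}{2t}=\eps\,\frac{h(t)-h(\eps)}{\eps^2-t^2}
\]
is non-negative and non-increasing. As $t\to0$, both $\psi$ and $G_\pm'$ are $O(t^{-s})$, which gives the behaviour at the origin. The bound on $G$ follows from $0\le G_-\le G_+\le2\mu(\rho)/r$.

Let $G_0=G-\eta h(r)$. For fixed $t$, the expression $G_0+(z+q)\cdot\nabla G_0$ is a quadratic polynomial in $\kappa$ with leading coefficient $\eps t\psi'\le0$. At $\kappa=\pm1$ it equals $((t\pm\eps)G_\pm)'=P'(t)$. So it is at least $P'(t)$. The same operator maps $h(r)$ to $h(r)+(t+\eps\kappa)h'(r)\ge P'(r)$.

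For the gradient, put $U=\mu(r)/(tr)$ and $\tau=\max\{t,\eps\}/r\in[\frac12,1]$. From $|h(t)-h(\eps)|\le\mu(r)|t-\eps|/(t\eps)$ we get
\[
\psi\le U,\qquad|G_+'|=\Big|\frac{th'(t)}r+\frac{\eps(h(t)-h(\eps))}{r^2}\Big|\le2\tau U .
\]
Since $P''(u)=-\mu'(u)/u$, and $\mu$ is concave with $\mu(0)=0$,
\begin{equation}\label{eq:Gminus}
|G_-'|=\frac1{(t-\eps)^2}\Big|\int_\eps^t\frac{u-\eps}u\mu'(u)\dd u\Big|\le\frac{|\mu(t)-\mu(\eps)|}{t\,|t-\eps|}\le\frac{\mu(\tau r)}{t\,\tau r}\le\frac U\tau .
\end{equation}
Adding the radial and angular parts, we obtain
\[
\frac{|\nabla G_0|^2}{U^2}\le\Big((1+\kappa)\tau+\frac{1-\kappa}{2\tau}\Big)^2+1-\kappa^2 .
\]
The right-hand side is convex in $\tau$. At $\tau=1$ and $\tau=\frac12$ it equals $4-\frac34(1\mp\kappa)^2\le4$. As $|h'(r)|\le U$, the gradient bound follows.

Finally let $t\ge1$. Then $|G_+'|\le2\mu(\rho)/r^2$. If $\eps\ge\rho$, then $G_-=0$. Otherwise \eqref{eq:Gminus} gives $|G_-'|\le\mu(\rho)/t^2\le2\mu(\rho)/r^2$.
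\end{proof}

\section{Cones which are regular away from the vertex}\label{sec:cones}
Let $E$ be a non-trivial minimizing cone in $\R^3_+$. In this section we assume that $\Sigma\subset\{0\}$ and that $M\cap\R^3_+$ is a $C^1$ surface. Then $\gamma=M\cap S^2$ is a finite union of disjoint $C^1$ curves, each of which is closed or ends on $\{x_3=0\}$.

We call a vector horizontal if its third component vanishes. The outer normal $\nu_E$ is never vertical. This follows from $\nu_E\cdot x=0$ if $x_3>0$, and from Young's law if $x_3=0$. We write the horizontal part of $\nu_E$ as $gN$ with $g>0$ and $|N|=1$. Subscripts $x,y$ denote evaluation.

\begin{Proposition}\label{prop:cones}
Under these assumptions, $E$ is a Young wedge.
\end{Proposition}
\begin{proof}
If $N$ is constant, then $E$ is invariant in the horizontal direction orthogonal to $N$. The claim then follows from \eqref{eq:cyl} and Theorem \ref{thm:known}(d). Suppose that $N$ is not constant, and set
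\[
\bar N=\frac{\int_\gamma gN}{\int_\gamma g},\qquad b=|\bar N|<1,\qquad a=\frac{|N-\bar N|^2}{1+b^2}=1-\frac{2\bar N}{1+b^2}\cdot N>0 .
\]
Lemma \ref{lem:stab} below and $2a_xa_y\le a_x^2+a_y^2$ give
\[
\frac12\int_\gamma\int_\gamma k\,|N_x-N_y|^2a_xg_xg_y\le\int_\gamma\int_\gamma m\,a_x^2g_xg_y<\infty .
\]
We reach a contradiction by proving that, for every $x\in\gamma$ with $x_3>0$,
\begin{equation}\label{eq:point}
\int_\gamma m\,g_y\dd y<\frac1{2a_x}\int_\gamma k\,|N_x-N_y|^2g_y\dd y .
\end{equation}

Choose a horizontal unit vector $p\perp N_x$ with $x\cdot p\ge0$, and take $\Gamma$ from Proposition \ref{prop:barrier}. Set $Y=\pm e_3\times\nabla\Gamma$, with the sign chosen so that $Y\cdot N_x=-\partial_p\Gamma$. Orient $\gamma$ by the unit tangent $T$ with $\nu_E=y\times T$. Since $y\cdot\nabla\Gamma=-\Gamma$, we have almost everywhere on $\gamma$
\[
\pm Y\cdot gN=(e_3\times\nabla\Gamma)\cdot(y\times T)=y_3\,\partial_T\Gamma+T_3\Gamma=\partial_T(y_3\Gamma).
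\]
The function $y_3\Gamma$ is absolutely continuous along $\gamma$ and vanishes at its end points. Hence $\int_\gamma Y\cdot gN=0$.

Write $D=|N_x-N_y|$ and $\delta=|N_x-\bar N|\le1+b$. Then
\[
-\int_\gamma g\,\partial_p\Gamma=\int_\gamma g\,Y\cdot(N_x-N_y)\le\int_\gamma|\nabla\Gamma|Dg,\qquad\delta\int_\gamma g\le\int_\gamma Dg .
\]
By Young's inequality,
\begin{align*}
\int_\gamma(\lambda_b-\partial_p\Gamma)g&\le\frac1\delta\int_\gamma\big(\lambda_b+(1+b)|\nabla\Gamma|\big)Dg\\
&\le\int_\gamma\frac{(\lambda_b+(1+b)|\nabla\Gamma|)^2}{2(1+b^2)k}\,g+\frac{1+b^2}{2\delta^2}\int_\gamma kD^2g .
\end{align*}
Now \eqref{eq:point} follows from \eqref{eq:barrier}.
\end{proof}

\begin{Lemma}\label{lem:stab}
Let $V$ be a horizontal vector with $|V|\le1$, and let $a=1-V\cdot N$. Then
\[
\frac12\int_\gamma\int_\gamma k\,|N_x-N_y|^2a_xg_xg_y\le\int_\gamma\int_\gamma m\,a_xa_yg_xg_y .
\]
\end{Lemma}
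\begin{proof}
\emph{Step 1: Second variation.} Let $X$ be a smooth horizontal vector field with compact support in $U\setminus\{0\}$, where $U$ is a ball. Its flow $\Phi_\tau$ preserves $\R^3_+$. Set $u=\chi_E+\frac{1-\sigma}2\chi_{\{x_3<0\}}$, $K_\delta(x)=(|x|^2+\delta^2)^{-(3+s)/2}$, and
\[
F_\delta^X(\tau)=\frac12\iint_{(U^c\times U^c)^c}\big(u(\Phi_{-\tau}x)-u(\Phi_{-\tau}y)\big)^2K_\delta(x-y)\dd x\dd y .
\]
Up to an additive constant, $F_0^X(\tau)=\mathcal C(\Phi_\tau E;U)$. After a change of variables, the first two $\tau$-derivatives of the integrand are bounded by $C(u_x-u_y)^2K(x-y)$. Thus the derivatives of $F_\delta^X$ converge to those of $F_0^X$ as $\delta\to0$.

For the moment replace $u$ by a mollification, and let $\delta>0$. Put $f=-X\cdot\nabla u$ and $\mathcal Lu(x)=\int(u_x-u_y)K_\delta(x-y)\dd y$. Then $(F_\delta^X)'(0)=2\int f\mathcal Lu$, and
\[
\tfrac12(F_\delta^X)''(0)=\int f\mathcal Lf-\int(X\cdot\nabla f)\mathcal Lu=\int f\,(\mathcal Lf+X\cdot\mathcal L\nabla u)+\int(\dv X)f\mathcal Lu .
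\]
With $\tilde X=(\dv X)X$, this reads
\[
(F_\delta^X)''(0)-(F_\delta^{\tilde X})'(0)=2\iint K_\delta(x-y)\,(X_x\cdot\nabla u_x)\,\big((X_x-X_y)\cdot\nabla u_y\big).
\]
For fixed $\delta$ we may remove the mollification. The horizontal gradient of $u$ is then the measure $-gN\,\mathcal H^2|_M$. Let $\Delta=X_x-X_y$. After symmetrizing in $x$ and $y$, the right-hand side becomes
\[
Q_\delta(X)=\iint_{M\times M}K_\delta\,g_xg_y\big[(\Delta\cdot N_x)(\Delta\cdot N_y)+\det(X_y,\Delta)\det(N_x,N_y)\big].
\]
The last term vanishes unless both points lie in the support of $X$, and $|\det(N_x,N_y)|\le|N_x-N_y|$. By Lemma \ref{lem:sob} below, $Q_0(X)$ converges absolutely. Minimality therefore gives $Q_0(X)\ge0$.

The same lemma shows that $Q_0$ is continuous under convergence in $C^0\cap H^{\bar s}$, for fields supported in a fixed compact subset of $M\setminus\{0\}$. By mollifying in charts, we may thus take $X=\zeta(N-V)$ with $\zeta\in C_c^\infty(\R^3\setminus\{0\})$. For this field, $X\cdot N=\zeta a$ and $\Delta\cdot N_y=(\zeta_x-\zeta_y)a_y-\frac12\zeta_x|N_x-N_y|^2$. The inequality $Q_0(X)\ge0$ becomes
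\begin{equation}\label{eq:stab}
\iint_{M\times M}K\,\zeta_x^2|N_x-N_y|^2a_xg_xg_y\le\iint_{M\times M}K\,(\zeta_x-\zeta_y)^2a_xa_yg_xg_y .
\end{equation}

\emph{Step 2: Pairing of scales.} Let $\zeta=|x|^{-\beta}\psi(\log|x|)$, where $\psi\in C_c^\infty(\R)$ and $\int\psi^2=1$. Write the two points as $e^rx$ and $e^{r+\tau}y$ with $x,y\in\gamma$. The measure $K\dd\mathcal H^2\dd\mathcal H^2$ becomes
\[
e^{\beta(2r+\tau)}\big(4\sinh^2\tfrac\tau2+4w^2\big)^{-\frac{3+s}2}\dd r\dd\tau\dd x\dd y .
\]
Integrating $e^{\beta(2r+\tau)}\zeta^2$ in $r$ gives $e^{\beta\tau}$. Pairing $\tau$ with $-\tau$, we obtain the kernel $k$ on the left of \eqref{eq:stab}. On the right, the integration in $r$ gives
\[
2(\cosh\beta\tau-1)+\int(\psi(r)-\psi(r+\tau))^2\dd r\le(\cosh\beta\tau-1)\Big(2+\frac2{\beta^2}\int\psi'^2\Big).
\]
It remains to let $\int\psi'^2\to0$.
\end{proof}

\begin{Lemma}\label{lem:sob}
We have $N\in H^{\bar s}_{loc}(M\setminus\{0\})$, up to and including the contact line.
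\end{Lemma}
\begin{proof}
Fix a point of $M\setminus\{0\}$, and rotate about $e_3$ so that $N=e_1$ there. Near this point, $E$ coincides with $E_*=\{(x_1,y):y\in\R^2_+,\ x_1<f(y)\}$ for a bounded Lipschitz function $f$ of $y=(x_2,x_3)$. Varying $f$ gives, for Lipschitz $\varphi$ supported near the point,
\[
\iint_{\R^2_+\times\R^2_+}(\varphi_y-\varphi_{y'})\int_0^{f_y-f_{y'}}K(\tau,y-y')\dd\tau\dd y\dd y'=-\int_{\R^2_+}\varphi_y\,H(f_y,y)\dd y,
\]
where $H=\sigma K*\chi_{\{x_3<0\}}+2K*(\chi_{E_*}-\chi_E)$. The first summand of $H$ depends only on $x_3$, and the second is smooth near the point.

Let $f^h$ be a difference quotient of $f$ in the direction $x_2$. It is bounded uniformly in $h$, and
\[
\Big|\iint_{\R^2_+\times\R^2_+}(\varphi_y-\varphi_{y'})(f^h_y-f^h_{y'})K^h(y,y')\Big|\le C\int|\varphi| .
\]
Here $K^h$ is symmetric and comparable to $|y-y'|^{-3-s}$, uniformly in $h$. Taking $\varphi=\chi^2f^h$ with a cut-off $\chi$, we find that $\chi f^h$ is bounded in $H^{\bar s}(\R^2_+)$. So $\partial_{x_2}f$ is locally in $H^{\bar s}$, and so is $N=(1,-\partial_{x_2}f,0)/\sqrt{1+(\partial_{x_2}f)^2}$.
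\end{proof}

\section{Liouville theorem in the half-space}\label{sec:liouville}
It remains to remove the regularity assumption of Section \ref{sec:cones}. We begin with the linearized problem. Let $D=\R^d$ or $D=\R^d_+$ with $d\ge1$, let $\alpha\in(0,s)$, and set
\[
\mathcal E(u,\psi)=\iint_{D\times D}\frac{(u(y)-u(y'))(\psi(y)-\psi(y'))}{|y-y'|^{d+1+s}}\dd y\dd y' .
\]
A \emph{solution} is a function $u\in C(\overline D)\cap H^{\bar s}_{loc}(\overline D)$ such that $|u(y)|\le C(1+|y|)^{1+\alpha}$ and $\mathcal E(u,\psi)=0$ for all $\psi\in C_c^\infty(\R^d)$. The test functions need not vanish on $\partial D$.

\begin{Proposition}\label{prop:liouville}
Every solution is affine. If $D=\R^d_+$, then it does not depend on $y_d$.
\end{Proposition}
\begin{proof}
Suppose that a solution satisfies $\int_{D\cap B_R}u^2\le CR^{d+2\kappa}$ for all $R\ge1$, where $\kappa<1+s$. By density we may test with $\chi^2u$, where $\chi$ is a cut-off at scale $R$. This gives
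\[
[u]^2_{H^{\bar s}(D\cap B_R)}\le\iint_{D\times D}|u(y)u(y')|\frac{(\chi(y)-\chi(y'))^2}{|y-y'|^{d+1+s}}\le CR^{d+2\kappa-2\bar s}.
\]
If $D+h=D$, then $u(\cdot+h)-u$ is again a solution. For large $R$, its $L^2$ norm on $D\cap B_{R/2}$ is at most $C|h|^{\bar s}[u]_{H^{\bar s}(D\cap B_R)}$. So taking such a difference lowers $\kappa$ by $\bar s$.

It follows that all such differences of sufficiently high order vanish. Hence $u$ is a polynomial in the corresponding variables, of degree at most one by the growth bound. This settles the case $D=\R^d$.

In the half-space, $u=u_0(y_d)+\sum_{i<d}y_iu_i(y_d)$. Each $u_i=u(\cdot+e_i)-u$ is a solution, hence constant by Lemma \ref{lem:1d} below. The functions $y_i$ with $i<d$ are solutions by reflection symmetry. Therefore $u_0$ is a solution, and it is constant as well.
\end{proof}

\begin{Lemma}\label{lem:1d}
A solution in $\R^d_+$ which depends only on $y_d$ is constant.
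\end{Lemma}
\begin{proof}
Integrating out the tangential variables, we may assume $d=1$. By averaging dilations of $u$, we may also assume that $V(x)=e^{-sx/2}\frac{\mathrm d}{\mathrm dx}u(e^x)$ is smooth, and that $V$ and its derivatives are $O(e^{(1+\alpha-s/2)|x|})$.

Let $\psi'\in C_c^\infty((0,\infty))$ be arbitrary, which is allowed because $\psi(0)$ is free. Writing differences as integrals of derivatives, we get
\[
0=\frac{s(1+s)}2\mathcal E(u,\psi)=\int_0^\infty\!\!\int_0^\infty\psi'(y)u'(y')\big(|y-y'|^{-s}-\max\{y,y'\}^{-s}\big)\dd y'\dd y .
\]
So the inner integral vanishes for every $y$. Expand $(1-\tau)^{-s}=1+\sum_{j\ge1}c_j\tau^j$, where $c_j>0$. Set $l_j=j+s/2$ and $g_j(x)=e^{-l_j|x|}$. In logarithmic variables the equation reads $\sum_jc_j\,g_j*V=0$. The evenness of this kernel is the symmetry $t\leftrightarrow1/t$ of \cite{Svi}. Applying $l_1^2-\partial_x^2$, we obtain
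\[
\sum_{j\ge1}c_j\big(2l_jV-(l_j^2-l_1^2)\,g_j*V\big)=0 .
\]
For $j\ge2$ we have $(l_j^2-l_1^2)\,g_j*\cosh(l_1\cdot)=2l_j\cosh(l_1\cdot)$. Since $\alpha<s$, the quotient $V/\cosh(l_1\cdot)$ tends to $0$ at $\pm\infty$. At a positive maximum of this quotient, all terms of the series would be non-negative and the first one positive. Hence $V\le0$, and in the same way $V\ge0$.
\end{proof}

\section{Regularity of flat minimizers up to the boundary}\label{sec:flat}
Fix $\alpha\in(0,s)$. We write $(\Omega,E)\in\mathcal A_R$ if $\Omega$ satisfies the $R$-ball condition and $E$ is an $R^{-s}$-minimizer in $B_R$. In that case $(\Omega/r,E/r)\in\mathcal A_{R/r}$. For a unit vector $\xi$, we call $E$ \emph{$(\eps,\xi)$-flat in $B_r(x)$} if, inside this ball,
\[
\Omega\cap\{x':(x'-x)\cdot\xi<-\eps r\}\subset E\subset\{x':(x'-x)\cdot\xi<\eps r\}.
\]

\begin{Proposition}\label{prop:eps}
There is $\eps=\eps(n,s,\sigma,\alpha)>0$ with the following property. Let $(\Omega,E)\in\mathcal A_{1/\eps}$ and $0\in M\cap\partial\Omega$. If $E$ is $(\eps,\xi)$-flat in $B_2$ and $\xi\cdot\nu(0)=\cos\theta$, then $0$ is a regular point, with $\Psi\in C^{1,\alpha}$.
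\end{Proposition}
\begin{proof}
Fix a large $j_0$, and then let $\eps$ be small. At every $x\in M\cap B_1$ we can start the iteration of Lemma \ref{lem:improve} below with $\xi_0=\dots=\xi_{j_0}$ within distance $C\eps$ of $\xi$. The limit $\xi(x)=\lim\xi_j$ is close to $\xi$, and $E$ is $(Cr^\alpha,\xi(x))$-flat in $B_r(x)$ for all $r\le1$. Moreover, $\xi(x)\cdot\nu(x)=\cos\theta$ if $x\in\partial\Omega$.

Let $x,x'\in M\cap\overline{B_{1/4}}$ and $r=|x-x'|$. Flatness gives $|\xi(x)\cdot(x'-x)|\le Cr^{1+\alpha}$. The hyperplane through $x$ orthogonal to $\xi(x)+\xi(x')$ is transversal to the wall. So it meets $\Omega\cap B_r(x)$ in a set containing an $(n-1)$-dimensional ball of radius $cr$. For $x''$ in this ball, flatness at $x$ and at $x'$ forces $|(x''-x)\cdot(\xi(x)-\xi(x'))|\le Cr^{1+\alpha}$. The vector $\xi(x)-\xi(x')$ is parallel to the hyperplane, and therefore $|\xi(x)-\xi(x')|\le Cr^\alpha$.

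Whitney's extension theorem yields $\Psi\in C^{1,\alpha}(\R^n)$ with $\Psi=0$ and $\nabla\Psi=\xi(\cdot)$ on $M\cap\overline{B_{1/4}}$. By transversality, both sets $\Omega\cap\{\pm\Psi>0\}$ are connected in a suitable neighbourhood of $0$. They do not meet $M$, so $\chi_E$ is constant on each. Flatness at $0$ shows that $E=\Omega\cap\{\Psi<0\}$ there. Hence $M=\overline\Omega\cap\{\Psi=0\}$ near $0$, and the angle condition follows.
\end{proof}

\begin{Lemma}\label{lem:improve}
Let $(\Omega,E)\in\mathcal A_1$ and $0\in M$, and let $p$ be a boundary point nearest to $0$. Call unit vectors $\xi_0,\dots,\xi_j$ admissible if, for all $i\le j$,
\begin{itemize}
\item $E$ is $(2^{-i\alpha},\xi_i)$-flat in $B_{2^{-i}}$;
\item $|\xi_i-\xi_{i-1}|\le4\cdot2^{-i\alpha}$ if $i\ge1$;
\item $\xi_i\cdot\nu(p)=\cos\theta$ if $2^{-i}\ge d_\Omega(0)$.
\end{itemize}
If $j\ge j_0(n,s,\sigma,\alpha)$, then every admissible list can be extended by a vector $\xi_{j+1}$.
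\end{Lemma}
\begin{proof}
Suppose that there are counterexamples with $j\to\infty$. Dilate them by $R_j=2^j$ to obtain $(\Omega_j,E_j)\in\mathcal A_{R_j}$. Set $a_j=R_j^{-\alpha}$ and $\ell_j=d_{\Omega_j}(0)$, and let $\nu_j$ be the normal at the nearest point. Admissibility gives $|\xi_j\cdot\nu_j-\cos\theta|\le Ca_j\ell_j^\alpha$. After passing to a subsequence and rotating, we are in one of two cases.
\begin{enumerate}
\item[(I)] $\ell_j\to\ell<\infty$, $\nu_j=\sin\theta\,e_{n-1}+\cos\theta\,e_n$, and $|\xi_j-e_n|\le Ca_j$. We set $D=\{y\in\R^{n-1}:y_{n-1}\sin\theta>-\ell\}$.
\item[(II)] $\ell_j\to\infty$ and $\xi_j=e_n$. We set $D=\R^{n-1}$.
\end{enumerate}
Flatness at the larger scales gives
\begin{equation}\label{eq:growth}
E_j\,\Delta\,(\Omega_j\cap\{z<0\})\subset S_j:=\{x=(y,z):|z|\le Ca_j(1+|x|)^{1+\alpha}\}.
\end{equation}
For $|x|\ge R_j$ this inclusion is trivial.

Let $u$ be the linear function from Lemma \ref{lem:blow} below. Choose unit vectors $\xi_{j+1}=e_n-a_j(\nabla u,0)+O(a_j^2)$. In case (I) we have $\partial_{n-1}u=0$, so we can arrange that $\xi_{j+1}\cdot\nu_j=\cos\theta$. By the lemma, $E_j$ is $(o(a_j),\xi_{j+1})$-flat in $B_1$.

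Any limit $(\xi',0)$ of $(\xi_j-\xi_{j+1})/a_j$ satisfies $|\xi'\cdot y|\le1$ for $y\in D$ with $|y|<1$, because $E_j$ is $(a_j,\xi_j)$-flat in $B_1$. Thus $|\xi'|\le1$. The extended list is therefore admissible for large $j$, a contradiction.
\end{proof}

For $A\subset\R^n$ we write $\tilde A=\{(y,\zeta):(y,a_j\zeta)\in A\}$.

\begin{Lemma}\label{lem:blow}
In the situation above there is a linear function $u$, with $\partial_{n-1}u=0$ in case (I), such that along a subsequence, locally in the Hausdorff sense,
\[
\spt\tilde E_j\to\{y\in\overline D,\ \zeta\le u(y)\},\qquad\spt(\tilde\Omega_j\setminus\tilde E_j)\to\{y\in\overline D,\ \zeta\ge u(y)\}.
\]
\end{Lemma}
\begin{proof}
Along a subsequence, the two supports converge to closed sets $F^+$ and $F^-$ whose union is $\overline D\times\R$. Set
\[
\overline u(y)=\max\{\zeta:(y,\zeta)\in F^+\},\qquad\underline u(y)=\min\{\zeta:(y,\zeta)\in F^-\}.
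\]
Then $\overline u$ is upper semicontinuous, $\underline u$ is lower semicontinuous, and $\underline u\le\overline u$. By \eqref{eq:growth}, both are $O((1+|y|)^{1+\alpha})$. Also $\underline u(0)\le0\le\overline u(0)$.

We will use that $R_j^{-s}=o(a_j)$ and that $|S_j\cap B_T|\le Ca_jT^{n+\alpha}$ for $T\ge1$. We enlarge the constant in $S_j$ when necessary. In case (II), the normals at the boundary points nearest to a fixed bounded set differ from $\nu_j$ by at most $C\min\{1,\ell_j/R_j\}\le Ca_j\ell_j^\alpha$. For graphs of slope $O(a_j)$, the term $\omega\,d_{\Omega_j}^{-s}$ in Lemma \ref{lem:curv} is then $O(a_j\ell_j^{\alpha-s})=o(a_j)$ on that set. Balls in $\R^{n-1}$ are denoted by $B'$.

\emph{Step 1: $\overline u=\underline u$.} Suppose that $\overline u(y_0)=\zeta_0$ and $\underline u(y_0)=\zeta_0-4\delta$ with $\delta>0$. Let $\eps<\delta/4$. Choose $r_0<1$ such that $\zeta_0-4\delta-\eps<\underline u\le\overline u<\zeta_0+\eps$ on $\overline D\cap\overline{B'_{r_0}(y_0)}$. If $y_0\in D$, we also require $B'_{r_0}(y_0)\subset D$.

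For $r<r_0/2$, consider the box $(D\cap B_r'(y_0))\times(\zeta_0-3\delta,\zeta_0-\delta)$. For infinitely many $j$, one of $\tilde E_j$ and $\tilde\Omega_j\setminus\tilde E_j$ fills a third of it. By exchanging phases and reflecting $z$, we may assume that $\tilde\Omega_j\setminus\tilde E_j$ does. Take a radial $\chi\in C_c^\infty(B_1')$ with $0\le\chi\le1=\chi(0)$, and define
\begin{gather*}
\phi(y)=\zeta_0+2\eps-3\eps\chi\Big(\frac{y-y_0}r\Big)-\eps(y-y_0)_{n-1},\\
A_j=E_j\cap\{z>a_j\phi(y)\}\cap\mathcal Z,\qquad\mathcal Z=B'_{r_0}(y_0)\times(-1,1).
\end{gather*}
For large $j$ we have $|A_j|>0$, since $\phi(y_0)<\zeta_0$. We also have $A_j\subset B_r'(y_0)\times(-Ca_j,Ca_j)$.

The box lies below the graph of $\phi$. The points of $E_j\setminus A_j$ above the graph of $a_j\phi$ lie in $S_j\setminus\mathcal Z$. Hence
\[
J_{a_j\phi}(A_j,\Omega_j\setminus E_j)\ge c\delta r^{-1-s}a_j|A_j|,\qquad J_{a_j\phi}(E_j\setminus A_j,A_j)\le C(r_0)\,a_j|A_j| .
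\]
In case (I), the $y_{n-1}$-derivative of the bump vanishes on $\partial D$. Therefore $\partial_{n-1}\phi\le-\eps+C\eps r^{-1-s}\dist(y,\partial D)^s$. On $A_j$ we have $\dist(y,\partial D)\le Cd_{\Omega_j}+o(1)$. So the argument of $\omega$ in Lemma \ref{lem:curv} is
\[
\cos\theta-a_j\sin\theta\,\partial_{n-1}\phi+o(a_j)\ge\cos\theta-Ca_j\eps r^{-1-s}d_{\Omega_j}^s .
\]
In both cases we conclude that $h_{a_j\phi}\ge-a_j(C\eps r^{-1-s}+o(1))$ on $A_j$. Lemma \ref{lem:comp} now gives $(c\delta-C\eps)r^{-1-s}\le C(r_0)$. This is false if first $\eps$ and then $r$ are small. Thus $u:=\overline u=\underline u$ is continuous, $u(0)=0$, and the supports converge as stated.

\emph{Step 2: An energy inequality.} Let $\phi\in C(\R^{n-1})\cap H^{\bar s}_{loc}(\R^{n-1})$ be such that $\{y\in\overline D:\phi\le u\}$ is bounded, and put $v=\min\{u,\phi\}$. Define $A_j$ as above, now with $\mathcal Z=B_T'\times(-1,1)$ and $T$ large. For large $j$, the sets $\tilde A_j$ lie in a bounded set which does not depend on $T$.

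We apply Lemma \ref{lem:comp} with horizontal planes, that is, with $h_0$ and $J_0$. In case (I), $|h_0|\le CR_j^{-s}(1+d_{\Omega_j}^{-s})$ on $A_j$. Integrating in $y_{n-1}$ first gives $\int_{A_j}d_{\Omega_j}^{-s}\le Ca_j$. So in both cases
\[
J_0(A_j,\Omega_j\setminus E_j)\le J_0(E_j\setminus A_j,A_j)+o(a_j^2).
\]
We divide by $a_j^2$ and pass to the variables $(y,\zeta)$. The kernel becomes $K(y-y',a_j(\zeta-\zeta'))$, which increases to $|y-y'|^{-n-s}$.

On the left we use Fatou's lemma. On the right, the contributing points of $E_j\setminus\mathcal Z$ lie in $S_j$, and they give at most $CT^{\alpha-s}$. The remaining pairs satisfy $\phi(y')<\zeta'<\zeta\le\phi(y)$. Since $\phi\in H^{\bar s}(B_T')$, dominated convergence applies to them. We integrate in $\zeta$ and $\zeta'$ and write $u'=u(y')$, $v'=v(y')$. The result is
\begin{equation}\label{eq:limit}
\iint_{D\times D}\frac{(u-u')_+^2-(v-u')_+^2}{|y-y'|^{n+s}}\le\iint_{(D\cap B_T')^2}\frac{(v-v')_+^2-(v-u')_+^2}{|y-y'|^{n+s}}+CT^{\alpha-s}<\infty .
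\end{equation}
Both integrands are non-negative.

\emph{Step 3: The limit equation.} Given a ball, let $\phi$ be a paraboloid which, on that ball, lies below the infimum of $u$ over the ball. Then $(v-u')_+=0$ for $y,y'$ in the ball. Hence \eqref{eq:limit} shows that $u\in H^{\bar s}_{loc}(\overline D)$.

Extend $u$ by even reflection. Take $\phi=u-\tau(\psi-\delta)$, where $0\le\psi\in C_c^\infty(\R^{n-1})$ and $\tau,\delta>0$. Then $v=u-\tau\psi_\delta$ with $\psi_\delta=(\psi-\delta)_+$. Letting $T\to\infty$ in \eqref{eq:limit} and symmetrizing gives $2\tau\mathcal E(u,\psi_\delta)\le\tau^2\mathcal E(\psi_\delta,\psi_\delta)$. As $\tau\to0$ and then $\delta\to0$, we obtain $\mathcal E(u,\psi)\le0$. Exchanging phases gives the opposite inequality. So $u$ is a solution in the sense of Section \ref{sec:liouville}, and Proposition \ref{prop:liouville} finishes the proof.
\end{proof}

\section{Proof of the main results}\label{sec:main}
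\begin{proof}[Proof of Theorem \ref{thm:cones}]
By Theorem \ref{thm:known}(d) and Lemma \ref{lem:federer} below with $n_0=2$, the set $\Sigma$ has dimension zero. By Theorem \ref{thm:known}(b), so has the set of interior singular points. Both sets are invariant under dilations, and hence they are contained in $\{0\}$. Now Proposition \ref{prop:cones} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
The bounds on $\Sigma$ follow from Lemma \ref{lem:federer}, with $n_0=2$ if $n=2$ and with $n_0=3$ otherwise. At a regular point, Proposition \ref{prop:eps} applies after a dilation, for every $\alpha<s$.
\end{proof}

The remaining lemma is Federer's dimension reduction.

\begin{Lemma}\label{lem:federer}
Assume that all non-trivial minimizing cones in $\R^{n_0}_+$ are Young wedges. Let $n\ge n_0$, and let $E$ be as in Theorem \ref{thm:known}. Then $\mathcal H^\kappa(\Sigma)=0$ for all $\kappa\ge0$ with $\kappa>n-n_0-1$.
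\end{Lemma}
\begin{proof}
Let $E_j\to E_\infty$ be a blow-up sequence as in Theorem \ref{thm:known}(c), and let $x_j\in\Sigma(E_j)$ converge to $x$. By the density estimates, the supports of both phases converge locally in the Hausdorff sense. In particular, $x$ lies on the interface of $E_\infty$. If $x$ were regular, then Proposition \ref{prop:eps} would apply to $E_j$ at $x_j$, at a fixed small scale and for large $j$. Hence $x\in\Sigma(E_\infty)$.

Suppose that $\mathcal H^\kappa(\Sigma)>0$. At $\mathcal H^\kappa$-almost every point of $\Sigma$, the Hausdorff content $\mathcal H^\kappa_\infty$ of $\Sigma$ has positive upper density. Moreover, this content is upper semicontinuous under Hausdorff convergence of compact sets; see \cite[Ch.~11]{Giu}. By the first paragraph, some blow-up at each such point again satisfies $\mathcal H^\kappa(\Sigma)>0$. After two blow-ups we obtain a minimizing cone with this property.

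If $n=n_0$, this contradicts the assumption. If $n>n_0$, then $\kappa>0$, and we can blow up once more at a point $x\neq0$. The limit is invariant in the direction $x$, which is parallel to the wall. By \eqref{eq:cyl}, its cross-section $E'$ is minimizing in $\R^{n-1}_+$, and $\mathcal H^{(\kappa-1)_+}(\Sigma(E'))>0$. The lemma follows by induction on $n$.
\end{proof}

\appendix
\section{Auxiliary inequalities}
\begin{Lemma}\label{lem:s}
For $s\in[0,1]$ and $u\in[1,\pi]$,
\[
\Xi(s)\le1,\qquad\Theta(s)u^s\le1.19\sqrt u,\qquad(1-s)^{3/4}\Theta(s)\pi^s\le1.245,\qquad\tfrac14\Theta(s)\pi^s+\tfrac12\Xi(s)\le0.85 .
\]
\end{Lemma}
\begin{proof}
The functions $\Xi$, $\Theta$, $\Theta\pi^s$ and $(1-s)^{3/4}\Theta\pi^s$ are log-concave. So each of them lies below the exponential of any tangent to its logarithm. Since $\Xi(0)=1$ and $\Xi'(0)=0$, the function $\Xi$ is decreasing.

The other three functions take the values $1.148\ldots$, $2.093\ldots$ and $1.240\ldots$ at $s=0.35$, $0.648$ and $0.35$. Their logarithmic derivatives at these points have modulus at most $0.02$, $0.002$ and $0.004$. Hence they are bounded by $1.19$, $2.1$ and $1.245$. As $2.1<1.19\sqrt\pi$, the second claim holds for $u=1$ and $u=\pi$, and therefore in between.

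For the last claim, note that $\frac14\Theta\pi^s$ increases on $[0,0.5]$. By monotonicity, the sum is at most $0.325+0.5$ on $[0,0.15]$, at most $0.495+0.337$ on $[0.45,0.5]$, and at most $0.525+0.301$ on $[0.5,1]$. At $s=0.3$ the two summands equal $0.4032\ldots$ and $0.4255\ldots$, with logarithmic derivatives $1.277\ldots$ and $-1.153\ldots$. The sum of the two resulting exponential majorants is convex, and it is less than $0.85$ at $s=0.15$ and at $s=0.45$.
\end{proof}

\begin{thebibliography}{DRVW25}
\bibitem[AFR23]{AFR} A. Audrito, J.-C. Felipe-Navarro, X. Ros-Oton, \emph{The Neumann problem for the fractional Laplacian: regularity up to the boundary}, arXiv:2006.10026.
\bibitem[BBC03]{BBC} K. Bogdan, K. Burdzy, Z.-Q. Chen, \emph{Censored stable processes}, Probab. Theory Related Fields 127 (2003).
\bibitem[Cab20]{Cab} X. Cabr\'e, \emph{Calibrations and null-Lagrangians for nonlocal perimeters and an application to the viscosity theory}, Ann. Mat. Pura Appl. 199 (2020).
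\bibitem[CCS20]{CCS} X. Cabr\'e, E. Cinti, J. Serra, \emph{Stable $s$-minimal cones in $\R^3$ are flat for $s\sim1$}, J. Reine Angew. Math. 764 (2020).
\bibitem[CRS10]{CRS} L. Caffarelli, J.-M. Roquejoffre, O. Savin, \emph{Nonlocal minimal surfaces}, Comm. Pure Appl. Math. 63 (2010).
\bibitem[CEL24]{CEL} O. Chodosh, N. Edelen, C. Li, \emph{Improved regularity for minimizing capillary hypersurfaces}, arXiv:2401.08028.
\bibitem[CSV19]{CSV} E. Cinti, J. Serra, E. Valdinoci, \emph{Quantitative flatness results and BV-estimates for stable nonlocal minimal surfaces}, J. Differential Geom. 112 (2019).
\bibitem[DPW18]{DPW} J. D\'avila, M. del Pino, J. Wei, \emph{Nonlocal $s$-minimal surfaces and Lawson cones}, J. Differential Geom. 109 (2018).
\bibitem[DM15]{DPM} G. De Philippis, F. Maggi, \emph{Regularity of free boundaries in anisotropic capillarity problems and the validity of Young's law}, Arch. Ration. Mech. Anal. 216 (2015).
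\bibitem[DMV22]{DMV} S. Dipierro, F. Maggi, E. Valdinoci, \emph{Minimizing cones for fractional capillarity problems}, Rev. Mat. Iberoam. 38 (2022).
\bibitem[DRVW25]{DRVW} S. Dipierro, X. Ros-Oton, E. Valdinoci, M. Weidner, \emph{The Neumann problem for the fractional Laplacian: optimal regularity via the Mellin transform}, arXiv:2510.13340.
\bibitem[DSVV26]{DSVV} S. Dipierro, O. Savin, E. Valdinoci, R. Villa, \emph{Regularity theory for non-local almost minimal surfaces via Euler--Lagrange inequalities at small scales}, arXiv:2610.38940.
\bibitem[Fal22]{Fall} M. M. Fall, \emph{Regional fractional Laplacians: boundary regularity}, J. Differential Equations 320 (2022).
\bibitem[FR22]{FR} M. M. Fall, X. Ros-Oton, \emph{Global Schauder theory for minimizers of the $H^s(\Omega)$ energy}, J. Funct. Anal. 283 (2022).
\bibitem[Giu84]{Giu} E. Giusti, \emph{Minimal surfaces and functions of bounded variation}, Birkh\"auser, 1984.
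\bibitem[MV17]{MV} F. Maggi, E. Valdinoci, \emph{Capillarity problems with nonlocal surface tension energies}, Comm. Partial Differential Equations 42 (2017).
\bibitem[Pag20]{Pag} V. Pagliari, \emph{Halfspaces minimise nonlocal perimeter: a proof via calibrations}, Ann. Mat. Pura Appl. 199 (2020).
\bibitem[SV13]{SV} O. Savin, E. Valdinoci, \emph{Regularity of nonlocal minimal cones in dimension 2}, Calc. Var. Partial Differential Equations 48 (2013).
\bibitem[Svi25]{Svi} P. Svinger, \emph{Boundary regularity for non-local operators with symmetric kernels and vanishing horizon}, arXiv preprint, 2025.
\bibitem[Tay77]{Tay} J. E. Taylor, \emph{Boundary regularity for solutions to various capillarity and free boundary problems}, Comm. Partial Differential Equations 2 (1977).
\bibitem[Wat59]{Wat} G. N. Watson, \emph{A note on Gamma functions}, Edinburgh Math. Notes 42 (1959).
\end{thebibliography}
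\end{document}
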